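# Fractal Weyl law for typical open partially expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ruelle resonances of an $\mathbb R$-extension of a one dimensional open expanding map, at high frequency $\nu$ in the neutral direction. The fractal Weyl conjecture predicts about $\nu^{\delta}$ resonances in a fixed annulus, where $\delta$ is the dimension of the trapped set. Only the upper bound was known. We prove the **matching lower bound** $\nu^{\delta-o(1)}$, with probability tending to one, after an arbitrarily small smooth random perturbation of the roof function. The perturbation does not depend on $\nu$. We also locate the circle on which these resonances accumulate, and compute the counting exponent outside it. The proof rests on the **expansion into rank one operators beyond the Ehrenfest time** of Faure and Weich.

## 1 Introduction

An open partially expanding map has the form $(x,y)\mapsto(\phi^{-1}(x),y+\tau(x))$, where $\phi^{-1}$ is expanding and has a Cantor set $K\subset\mathbb R$ as trapped set. Each frequency $\nu$ in the variable $y$ gives a transfer operator with a discrete spectrum of resonances. These operators are a standard model of chaotic scattering. They include those whose determinants are the Selberg zeta functions of convex co-compact hyperbolic surfaces.

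The fractal Weyl conjecture [Sj, LSZ, Zw] states that the number of long-lived resonances grows like a power of the frequency, with exponent given by the dimension of the trapped set. In this model it predicts $\nu^{\delta+o(1)}$ resonances in a fixed annulus, with $\delta=\dim_HK$. Arnoldi, Faure and Weich [AFW] proved the upper bound, and their numerical results suggest that it is attained. We prove that it is attained for typical roof functions $\tau$.

Faure and Weich [FW] write a high power of the transfer operator as a sum of rank one operators, one for each orbit, and then keep only the diagonal terms in a Hilbert–Schmidt norm. They use this to bound the spectral radius from above. We use the same two steps to produce many eigenvalues.

Section 2 defines the model. Section 3 states the results, compares them with earlier work and sketches the proof. Sections 4 to 9 contain the proofs. Appendix A collects facts about topological pressure and Appendix B facts about subharmonic functions.

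## 2 The model

### 2.1 Iterated function system

We use the setting of [AFW, FW].

**Definition 2.1.** Let $I_1,\dots,I_N$, $N\ge2$, be disjoint compact intervals with union $I$. Their indices are the vertices of a directed graph with primitive adjacency matrix. Each edge $i\rightsquigarrow j$ carries a smooth map $\phi_{i,j}:I_i\to\operatorname{Int}I_j$ with $0<|\phi_{i,j}'|\le\theta<1$. The images of these maps are pairwise disjoint, and $\phi^{-1}$ denotes their common inverse.

A **word** $w$ is a finite path in the graph, and $|w|$ is its number of edges. The word $uw$ is $u$ followed by $w$. Let $\phi_w$ be the composition of the maps along $w$ and $I_w$ its image. Thus $\phi_{uw}=\phi_w\circ\phi_u$ and $I_{uw}\subset I_w$. The **trapped set** is $K=\bigcap_n\bigcup_{|w|=n}I_w$.

For a function $f$, let $f_w(x)$ be the sum of $f$ over the $|w|$ successive images of $x$ along $w$. With $J=\log|(\phi^{-1})'|$ we have $|\phi_w'|=e^{-J_w}$. The bounded distortion estimates [Fa, Ch. 4] give, for $j\ge1$,
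$$|f_w^{(j)}|\le C_j\|f\|_{C^j},\qquad|\phi_w^{(j)}|\le C_je^{-J_w},\tag{2.1}$$
$$\operatorname{dist}(I_w,I_{w'})\ge c\,e^{-J_w}\quad\text{if }|w|=|w'|,\ w\ne w'.\tag{2.2}$$
When $f_w$ is needed only up to $O(1)$, we evaluate it at some fixed point of its domain.

For a $\phi^{-1}$-invariant probability measure $\mu$ on $K$, let $h(\mu)$ be its entropy, $\mu(f)=\int f\,d\mu$ and $\dim\mu:=h(\mu)/\mu(J)$. The topological pressure is $\Pr(f)=\max_\mu(h(\mu)+\mu(f))$. By Bowen's formula, $\delta:=\dim_HK=\max_\mu\dim\mu>0$, and the maximum is attained at a unique measure $\mu_\delta$.

### 2.2 The transfer operator and its resonances

Let $\tau,V\in C^\infty(I;\mathbb R)$ be the **roof function** and the **potential**, and put $G:=V-J$. The transfer operator is $\mathcal L_\nu u=e^{i\nu\tau+V}u\circ\phi^{-1}$. We work with its transpose
$$\mathcal M=\sum_{|w|=1}\mathcal M_w,\qquad\mathcal M_wu:=e^{i\nu\tau_w+G_w}\,u\circ\phi_w,$$
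where $\mathcal M_wu$ vanishes outside the domain of $\phi_w$. We have $\mathcal M_{uw}=\mathcal M_u\mathcal M_w$ and $\mathcal M^n=\sum_{|w|=n}\mathcal M_w$.

More generally, let $\mathcal Ku=\sum_wg_w\cdot u\circ\phi_w$ be a finite sum over nonempty words, with smooth complex weights. Its flat trace $\operatorname{Tr}^\flat\mathcal K$ is the sum of $g_w(x)/(1-\phi_w'(x))$ over the closed words, where $x$ is the fixed point of $\phi_w$.

**Theorem 2.2** [Ru]. **"Discrete spectrum".** *The function*
$$d_{\mathcal K}(z)=\exp\Big(-\sum_{j\ge1}\frac{z^j}{j}\operatorname{Tr}^\flat\mathcal K^j\Big)$$
*extends to an entire function. The essential spectral radius of $\mathcal K$ on $C^m(I)$ tends to $0$ as $m\to\infty$. Outside this radius, the eigenvalues of $\mathcal K$ are the inverses of the zeros of $d_{\mathcal K}$, with multiplicities.*

These inverses are the **Ruelle resonances**. We list them as $|\lambda_1|\ge|\lambda_2|\ge\cdots$, completing the list with zeros if it is finite. They are also the eigenvalues on a Sobolev space $H^m(I)$, outside the essential spectral radius on that space [BT, Lemma A.1].

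The trace formula shows that the resonances depend only on the values of the weights on $K$. For $\mathcal M$ it gives $|\lambda_1|\le e^{\Pr(G)}$, and this persists if the weight is multiplied by a function of modulus at most one.

### 2.3 Random roof functions

By (2.2) there are smooth functions $\chi_w$, equal to $1$ on $I_w$, with disjoint supports for words of equal length, and with $\|\chi_w\|_{C^m}\le C_me^{C_m|w|}$. Fix positive numbers $\sigma_k$ such that
$$\sigma_k^{1/k}\to0,\qquad\sigma_k\ge\exp(-k^{1.1})\ \text{ for large }k.\tag{2.3}$$
An example is $\sigma_k=\epsilon/k!$, for any $\epsilon>0$.

**Definition 2.3.** Given any $\tau_0\in C^\infty(I;\mathbb R)$, the **random roof function** is
$$\tau(x)=\tau_0(x)+\sum_{|w|\ge1}\sigma_{|w|}\,(\xi_w+\eta_wx)\,\chi_w(x),\tag{2.4}$$
where the $\xi_w,\eta_w$ are independent standard Gaussian variables.

By (2.3), the sum of the $C^m$ norms of the terms has finite expectation for every $m$. So $\tau$ is almost surely smooth. Moreover the $C^m$ norms of all its subseries are bounded by a single finite random variable.

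## 3 The main results

Let $\mathcal N(\nu,\gamma):=\#\{j:|\lambda_j|\ge e^\gamma\}$ count the resonances at frequency $\nu$. Put
$$\gamma_\mu:=\tfrac12h(\mu)+\mu(V-J),\qquad\gamma_{\rm Weyl}:=\gamma_{\mu_\delta}.$$

### 3.1 Theorems

The iterated function system, $V$ and $\tau_0$ are arbitrary. No captivity or non-integrability assumption is made.

**Theorem 3.1. "Fractal Weyl law".** *Let $\tau$ be given by (2.4). For every $\gamma<\gamma_{\rm Weyl}$,*
$$\frac{\log\mathcal N(\nu,\gamma)}{\log\nu}\longrightarrow\dim_HK\qquad\text{in probability, as }\nu\to\infty.\tag{3.1}$$

This is a special case of the next result.

**Theorem 3.2. "Counting exponent".** *Let $\tau$ be given by (2.4). For every $\gamma<\frac12\Pr(2G)$,*
$$\frac{\log\mathcal N(\nu,\gamma)}{\log\nu}\longrightarrow D(\gamma):=\max\{\dim\mu:\gamma_\mu\ge\gamma\}\qquad\text{in probability}.$$

We have $D(\gamma)=\delta$ for $\gamma\le\gamma_{\rm Weyl}$ and $D(\gamma)<\delta$ otherwise. So the threshold in Theorem 3.1 is sharp, and $\nu^{\delta-o(1)}$ resonances accumulate at the circle of radius $e^{\gamma_{\rm Weyl}}$.

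**Corollary 3.3. "Generic roof functions".** *Let $\mathcal U\subset C^\infty(I;\mathbb R)$ be the set of $\tau$ with the following property: along some set of integers $\nu$ of upper density one, $\mathcal N(\nu,\gamma)=\nu^{\delta+o(1)}$ for every $\gamma<\gamma_{\rm Weyl}$. Then $\mathcal U$ contains a dense $G_\delta$ set, and for every $\tau_0$ the function (2.4) lies in $\mathcal U$ almost surely.*

**Remark 3.4.** The Selberg zeta function at $\operatorname{Re}s=a$ corresponds to $\tau_0=-J$ and $V=(1-a)J$. Then $\gamma_{\rm Weyl}=(\frac\delta2-a)\mu_\delta(J)$. For the perturbed operators, the number of resonances outside the unit disc therefore has exponent $\delta$ if $a<\delta/2$, and a smaller exponent if $a>\delta/2$. This agrees with the concentration at half the classical escape rate observed in [LSZ].

**Remark 3.5.** Some condition on $\tau$ is necessary, since for $\tau=0$ the count does not depend on $\nu$. We determine the exponent and not a constant in front of $\nu^\delta$. We prove nothing about an individual prescribed system, such as an unperturbed hyperbolic surface.

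**Previously known results.**

- Fractal upper bounds go back to Sjöstrand [Sj]. See [GLZ] for hyperbolic manifolds, [NSZ] for obstacles and [AFW] for the present model. Smaller upper bounds near the edge of the spectrum appear in [Na, Dy] and recently in [Cu, So].
- For hyperbolic surfaces, the known lower bound in a strip up to height $T$ is essentially linear [GZ], while the conjectured order is $T^{1+\delta}$. In (3.1) this corresponds to the exponent $0$.
- To our knowledge, the fractal exponent had been reached only in exactly solvable models, the Walsh quantizations of open baker's maps [NZ].
- Subharmonicity in a parameter has been used to obtain generic lower bounds of other kinds, for large discs [CH] and at fixed frequency [BN]. That tiny random perturbations can produce Weyl laws for non-selfadjoint operators is an idea of Hager and Sjöstrand [HS], whose perturbations depend on the semiclassical parameter. Random roof functions are used in [Go] to study flat traces.

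### 3.2 Sketch of the proof

The upper bound is a diagonal approximation (Section 5). For the lower bound, the difficulty is that a non-selfadjoint operator can have many large singular values and no eigenvalues. We use three groups of the random variables in (2.4).

1. The $\xi_w$ with $|w|\approx(\log\nu)^{0.9}$ produce uniform phases. The mean of $\log|\lambda_1\cdots\lambda_k|$ can only decrease if some of these phases are replaced by zero. So we may restrict the dynamics to a subsystem of our choice. We choose one that runs through a cycle lasting many Ehrenfest times (Section 6).
2. The slopes $\eta_w$ of the same length separate the orbits. As a result, the propagator over one cycle has $\nu^{\dim\mu-o(1)}$ singular values of the expected size (Section 7).
3. A word much longer than the Ehrenfest time gives a rank one operator, whose range is determined by one end of the word and whose kernel is determined by the other. The variables $\xi_w$ of such words can therefore connect the outputs of the propagator to its inputs in any way we like. This turns singular values into eigenvalues (Section 8).

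The last variables are extremely small. They are used only once per cycle, and their cost disappears when we take the root of order the length of the cycle.

## 4 Asymptotic expansion

We fix some notation:
$$\ell:=\log\nu,\qquad p:=[\ell^{0.9}],\qquad L:=2p.$$
A **window** is a word of length $L$. By (2.3), $\nu\sigma_L\ge\nu^{1/2}$ for large $\nu$. "With high probability" means with probability tending to $1$ as $\nu\to\infty$.

We give $H^m(I)$ the norm $\|u\|^2=\sum_{j\le m}\nu^{-2j}\|u^{(j)}\|_{L^2}^2$, so that $\|u\|_\infty\le C\nu^{1/2}\|u\|$. Choose a point $x_w\in I_w$. Let $\mathcal M_w^{(l)}u$ be the image under $\mathcal M_w$ of the Taylor polynomial of $u$ at $x_w$ of degree less than $l$. The operator $\mathcal M_w^{(l)}$ has rank at most $l$. The next lemma is an elementary form of the expansion in [FW, Section 6].

**Lemma 4.1. "Finite rank expansion".** *For every word, $\|\mathcal M_w\|\le C\nu^{1/2}e^{G_w}$. If $\nu e^{-J_w}\le1$ and $1\le l\le m$, then*
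$$\|\mathcal M_w-\mathcal M_w^{(l)}\|\le C\nu^{1/2}e^{G_w}(\nu e^{-J_w})^{l-1/2}.$$
*The constant depends on $\tau$ only through a bound for $\|\tau\|_{C^m}$.*

*Proof.* By (2.1), multiplication by $e^{i\nu\tau_w+G_w}$ has norm at most $Ce^{G_w}$. With $\rho=e^{-J_w}$, we also have
$$\|(u\circ\phi_w)^{(j)}\|_{L^2}\le C\sum_{i\le j}\rho^{i-1/2}\|u^{(i)}\|_{L^2(I_w)}.$$
This gives the first bound if $\nu\rho\ge1$.

Suppose $\nu\rho\le1$, and let $R$ be the Taylor remainder. For $i\le l$ we have $\|R^{(i)}\|_{L^2(I_w)}\le C\rho^{l-i}\nu^l\|u\|$. For $i>l$ it is at most $\nu^i\|u\|$. Hence $\|R\circ\phi_w\|\le C\rho^{-1/2}(\nu\rho)^l\|u\|$, which is the second bound. The first follows from the case $l=1$ and $|u(x_w)|\le C\nu^{1/2}\|u\|$. ∎

Constants that depend on $\|\tau\|_{C^m}$ are almost surely finite and independent of $\nu$. They will be absorbed into small powers of $\nu$.

## 5 Diagonal approximation and the upper bound

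For $d\ge0$ define
$$\Gamma(d):=\max\{\gamma_\mu:\dim\mu\ge d\},$$
with $\Gamma(d)=-\infty$ for $d>\delta$.

**Proposition 5.1.** *Let $0<d<d'$ and $\gamma>\Gamma(d)$. Then $\log|\lambda_{[\nu^{d'}]}|<\gamma$ with high probability. If $d>\delta$, this holds for every smooth $\tau$ and all large $\nu$.*

*Proof.* It suffices to prove the bound with $\gamma$ replaced by any larger number. Choose $\epsilon>0$ with $(1+\epsilon)d<d'$ and put $\varkappa=\nu^{(1+\epsilon)d}$.

*Heavy and light segments.* A **segment** is a word $b$ with $J_b\ge(1+\epsilon)\ell$ such that no shorter initial subword has this property. Put $a_b=e^{2(G_b-\gamma|b|)}$.

Lemma A.1(3) gives $\beta\in[0,1]$ such that $\sum_wa_w^\beta e^{-(1-\beta)dJ_w}$, taken over all words, converges. So $\sum_ba_b^\beta\le C\varkappa^{1-\beta}$. Call $b$ heavy if $a_b\ge1/\varkappa$, and light otherwise. Then
$$\#\{\text{heavy segments}\}\le C\varkappa,\qquad\sum_{b\text{ light}}a_b\le C.\tag{5.1}$$
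If $d>\delta$ we take $\beta=0$ and declare all segments heavy.

Let $n=\lceil A\ell\rceil$, where $A$ is a large constant. A word of length $n$ splits uniquely into $O(A)$ segments, followed by a remainder of length $O(\ell)$. Call the word light if all its segments are light. By (5.1),
$$\sum_{w\text{ light}}e^{2G_w}\le C_A\,\nu^{C}e^{2n\gamma},\tag{5.2}$$
where the power of $\nu$ does not depend on $A$.

*Words with a heavy segment.* Sorting these words by their first heavy segment, we write their contribution to $\mathcal M^n$ as
$$\sum_{t<n}X_t\sum_{b\text{ heavy},\ |b|\le n-t}\mathcal M_b\,\mathcal M^{n-t-|b|},$$
where $X_t$ is the sum of the $\mathcal M_w$ over concatenations of light segments of total length $t$. Replacing $\mathcal M_b$ by $\mathcal M_b^{(m)}$ gives an operator of rank at most $Cnm\varkappa$. By Lemma 4.1 the error is at most $Ce^{Cn}\nu^{3/2-\epsilon(m-1/2)}$. We choose $m$, after $A$, so that this is less than $e^{n\gamma}$.

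*Light words.* Write $w=w'w''$ with $|w'|=L$, and fix $w'$, for which there are $\nu^{o(1)}$ choices. Let $\mathcal M^\circ$ denote the operators obtained by deleting from (2.4) the terms $\sigma_L\xi_C\chi_C$, where $C$ is a window. Then
$$\mathcal M_w=\Omega(w)\,\mathcal M_{w'}\mathcal M^\circ_{w''},\qquad\Omega(w)=\exp\Big(i\nu\sigma_L\sum\xi_C\Big),$$
where the sum is over the windows of $w$ that end in $w''$. As above, we may replace $\mathcal M^\circ_{w''}$ by $\mathcal M^{\circ(m)}_{w''}$, whose Hilbert–Schmidt norm is at most $C\nu^{1/2}e^{G_{w''}}$.

We have $|\mathbb E\,\Omega(w_1)\overline{\Omega(w_2)}|\le e^{-\nu/2}$ unless the two words have the same multiset of windows. A word $w''$ is covered by at most $n/L$ of its windows. So at most $n^{n/L}=\nu^{o(1)}$ words share a given multiset. Averaging over the $\xi_C$, we obtain the **diagonal approximation**
$$\mathbb E_\xi\Big\|\sum_{w''}\Omega(w)\mathcal M^{\circ(m)}_{w''}\Big\|_{HS}^2\le\nu^{1+o(1)}\sum_{w''}e^{2G_{w''}}.$$

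By (5.2) and Markov's inequality, with high probability $\mathcal M^n$ is the sum of an operator of rank $k_0=O(n\varkappa)$ and an operator of norm at most $\nu^{C_0}e^{n\gamma}$. Here $C_0$ does not depend on $A$. The $n$-th root of this norm bounds the essential spectral radius of $\mathcal M$.

Let $k=[\nu^{d'}]$, so that $k_0=o(k)$. If $\lambda_k$ lies outside that radius, Weyl's inequality between eigenvalues and singular values gives
$$|\lambda_k|^{nk}\le e^{Cnk_0}(\nu^{C_0}e^{n\gamma})^{k-k_0}.$$
In either case $\log|\lambda_k|\le\gamma+C_0/A+o(1)$, and $A$ is arbitrary. If $d>\delta$ there are no light words, and no randomness is used. ∎

## 6 Reduction to a cyclic subsystem

For an operator $\mathcal K$ as in Theorem 2.2 and $r\ge0$, put
$$v_{k,r}(\mathcal K):=\frac1k\sum_{j\le k}\log\max(|\lambda_j(\mathcal K)|,r),\qquad v_k:=v_{k,0}.$$
Sections 6 to 8 prove the following lower bound.

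**Proposition 6.1.** *Let $\mu$ be ergodic, $0<d<\dim\mu$ and $r>0$. With $k=[\nu^d]$,*
$$\liminf_{\nu\to\infty}\mathbb E\,v_{k,r}(\mathcal M)\ge\gamma_\mu.$$

### 6.1 The cycle

Lemma A.2 provides a set $\mathcal B$ of $e^{ph(\mu)+o(p)}$ words of length $p$ from vertex $1$ to itself. We call them **blocks**. They satisfy
$$J_b=\mathsf J+O(1),\quad G_b=\mathsf G+O(1),\qquad\mathsf J=p\mu(J)+o(p),\quad\mathsf G=p\mu(G)+o(p).$$
Moreover, a block can occur in a concatenation of blocks only at a position that is a multiple of $p$.

Define
$$s=[\ell^{0.095}],\qquad q=[\ell/\mathsf J-\tfrac32s]\asymp\ell^{0.1},\qquad A=[\ell^{0.2}],\qquad\Lambda=\lceil e^{\sqrt\ell}\rceil.$$
The Ehrenfest time thus corresponds to about $q+\frac32s$ blocks. Since $s\mathsf J\asymp\ell^{0.995}$, while $|\log\sigma_L|=O(\ell^{0.99})$, we have for large $\nu$
$$\nu\sigma_Le^{-(q+s+1)\mathsf J}\ge\exp(\ell^{0.99}),\qquad\nu e^{-(q+2s)\mathsf J}\le\exp(-\ell^{0.99}).\tag{6.1}$$

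A **cycle** is a word of the form
$$e\,y,\qquad e=u_A\,\mathsf t\,u_0,\qquad y=\mathsf s_1u_1\mathsf s_2u_2\cdots u_{A-1}\mathsf s_A.$$
The spacers $\mathsf s_i$ are fixed words of $s$ blocks, and $\mathsf t$ is a fixed word of $30q$ blocks. Each $u_i$ is a **free word** of $q$ blocks. A cycle therefore has $Y=Aq(1+o(1))\asymp\ell^{0.3}$ slots for blocks, and its length is $n=Yp\asymp\ell^{1.2}$.

We assign pairwise disjoint subsets of $\mathcal B$ to the $Y$ slots. A slot in a spacer receives one block. A slot in $u_i$ receives
$$M_i=M_0\Lambda^i\ \text{ blocks},\qquad M_0=[\Lambda^{-A-1}\#\mathcal B].$$
This is possible because $Y\le\Lambda$. Since $\Lambda^A=e^{o(p)}$, the number of choices for $u_i$ is
$$Q_i=M_i^q=\nu^{\dim\mu+o(1)}.$$
We have $Q_i\le\nu$, because the intervals $I_{u_i}$ are disjoint and much longer than $1/\nu$.

The expected size of the propagator over one cycle is
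$$\Xi:=e^{Y\mathsf G}(Q_1\cdots Q_A)^{1/2}=e^{n(\gamma_\mu+o(1))}.\tag{6.2}$$

### 6.2 Removing the other orbits

Let $\mathcal S$ be the set of windows that occur in concatenations of cycles. A window in $\mathcal S$ contains a full block, so it determines its position in the cycle. If it begins with a block, its second half is a block from the next slot. Consequently, a periodic path with all its windows in $\mathcal S$ is a shift of a concatenation of cycles, and this decomposition is unique.

Let $\tau^\circ$ be the series (2.4) without the terms $\sigma_L\xi_C\chi_C$, for windows $C$, and $\sigma_{|e|}\xi_e\chi_e$, for the words $e=u_A\mathsf tu_0$. From now on $\mathcal M^\circ_w$ refers to this roof function.

On $K$, the variables $\xi_C$ multiply the weight by $\sum_C\omega_C\chi_C$, with $\omega_C=e^{i\nu\sigma_L\xi_C}$. The law of each $\omega_C$ is within $O(e^{-\nu/2})$ of the uniform law on the circle, in total variation. There are only $\nu^{o(1)}$ windows, and $v_{k,r}$ is bounded. So we may assume that the $\omega_C$ are independent and uniform, at a cost $o(1)$ in $\mathbb Ev_{k,r}$.

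By Lemma B.1, $v_{k,r}$ is subharmonic in each $\omega_C$. Hence its expectation does not increase when we set $\omega_C=0$ for all $C\notin\mathcal S$. Let $\mathcal M'$ be the resulting operator. Then
$$\mathbb Ev_{k,r}(\mathcal M)\ge\mathbb Ev_{k,r}(\mathcal M')-o(1).\tag{6.3}$$

A window of $\mathcal S$ meets at most one free word. Let $\Omega_i(u_i)$ be the product of the $\omega_C$ over the windows that meet $u_i$. Different indices $i$ involve disjoint sets of variables, and
$$\mathbb E_\omega\,\Omega_i(u)\overline{\Omega_i(u')}=\delta_{uu'}.\tag{6.4}$$
The remaining windows contribute the same factor $\omega_*$ to every cycle.

Define the **return operator**, acting on functions on $I_1$, by
$$\mathcal R=\sum_ec_e\,\mathcal M^\circ_e\,\mathcal T,\qquad\mathcal T=\sum_y\Omega(y)\mathcal M^\circ_y,$$
where
$$\Omega(y)=\prod_{0<i<A}\Omega_i(u_i),\qquad c_e=\omega_*\,\Omega_A(u_A)\,\Omega_0(u_0)\,e^{i\nu\sigma_{|e|}\xi_e}.$$
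By the description of periodic paths, $\operatorname{Tr}^\flat\mathcal M'^{\,j}=0$ unless $n$ divides $j$, and $\operatorname{Tr}^\flat\mathcal M'^{\,jn}=n\operatorname{Tr}^\flat\mathcal R^j$. Thus $d_{\mathcal M'}(z)=d_{\mathcal R}(z^n)$, and
$$v_{k,r}(\mathcal M')\ge v_{nk}(\mathcal M')=\tfrac1n\,v_k(\mathcal R).\tag{6.5}$$

## 7 Separation of orbits

Put $F=i\nu\tau^\circ+G$ and
$$S(u_0,\dots,u_A):=F_{u_0\,y\,u_A\,\mathsf t}(x_{\mathsf t}),\qquad T(u_0,u_A):=\sum_y\Omega(y)\,e^{S(u_0,\dots,u_A)}.$$
So $T$ is a $Q_0\times Q_A$ matrix. It does not depend on the $\xi_e$.

**Proposition 7.1. "Many singular values".** *With high probability, $T$ has at least $Q_0/2$ singular values larger than $\Xi/\nu$.*

*Proof.* Note first that $e^{O(Y)}=\Lambda^{o(1)}=\nu^{o(1)}$.

*Step 1: only neighbouring free words interact.* Fix reference free words, all denoted by $*$. Put $\Theta_0(u_0)=S(u_0,*,\dots)-S(*,\dots,*)$ and, for $i\ge1$,
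$$\Theta_i(u_{i-1},u_i)=S(\dots,*,u_{i-1},u_i,*,\dots)-S(\dots,*,u_{i-1},*,*,\dots).$$
Then $\operatorname{Re}\Theta_i=O(q)$.

The increment $S(u_0,\dots,u_i,*,\dots)-S(u_0,\dots,u_{i-1},*,\dots)$ is a difference of two Birkhoff sums of $F$. Both start from the point reached just before $u_i$, and by (2.1) both have derivative $O(\nu)$ in that point. Changing $u_0,\dots,u_{i-2}$ moves the point within $I_{\mathsf s_{i-1}u_{i-1}\mathsf s_i}$, an interval of length $e^{-(q+2s)\mathsf J+O(q)}$. By (6.1), with high probability and uniformly in the free words,
$$S=S(*,\dots,*)+\sum_{i=0}^A\Theta_i+O(\Lambda^{-2}).\tag{7.1}$$

Define $Q_{i-1}\times Q_i$ matrices $B_i=(Q_i^{-1/2}e^{\Theta_i(u,v)})_{u,v}$. Put $D_i=\operatorname{diag}\Omega_i$ for $0<i<A$, and $D_A=\operatorname{Id}$. Let
$$X_0=\operatorname{diag}e^{\Theta_0},\qquad X_i=X_{i-1}B_iD_i.$$
By (7.1) and (6.4),
$$T=\kappa\,\Xi\,(X_A+X'),\qquad|\kappa|=e^{O(Y)},\qquad\mathbb E_\omega\|X'\|^2_{HS}\le Q_0/\Lambda.\tag{7.2}$$
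By (6.4) again, for $i<A$,
$$\mathbb E_\omega\,X_i^*X_i\ \text{ is diagonal, with entries at most }e^{O(Y)}Q_0/Q_i.\tag{7.3}$$

*Step 2: the rows of $B_i$ are almost orthogonal.* Write $B_iB_i^*=\Delta_i+E_i$, where $\Delta_i\ge e^{-Cq}$ is the diagonal part. We claim that
$$\mathbb E\|E_i\|_{HS}^2\le e^{O(q)}Q_{i-1}/\Lambda.\tag{7.4}$$
For $u\ne u'$,
$$|E_i(u,u')|^2=Q_i^{-2}\sum_{v,v'}\exp\big(\Theta_i(u,v)+\overline{\Theta_i(u',v)}+\overline{\Theta_i(u,v')}+\Theta_i(u',v')\big).$$
Each term has a deterministic modulus $e^{O(q)}$. Its phase is $\nu$ times the alternating sum of the Birkhoff sums of $\tau^\circ$ along the four trajectories $(u,v)$, $(u',v)$, $(u,v')$, $(u',v')$.

Let $j\in[1,q]$ be the last slot in which $u$ and $u'$ differ. Suppose that $v$ and $v'$ differ in a slot $j'\le j$, and let $C$ be the window that ends with block $j'$ of $v$.

The trajectories start in $I_{\mathsf t}$ and pass each position of the cycle exactly once. So the two trajectories containing $v$ each visit $I_C$ once, at points $z$ and $z'$. The two containing $v'$ never meet the support of $\chi_C$. The coefficient of $\eta_C$ in the phase is therefore $\nu\sigma_L(z-z')$.

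From the start of slot $j$ of $u$ to the end of slot $j'$ of $v$ there are at most $q+s+1$ blocks. By (2.2) and (6.1),
$$\nu\sigma_L|z-z'|\ge\exp(\ell^{0.99}-O(q)).$$
Averaging over the Gaussian variable $\eta_C$ makes such a term $O(\nu^{-\infty})$.

The remaining pairs $(v,v')$ agree in their first $j$ slots, so they form a proportion $M_i^{-j}$ of all pairs. For given $u$ and $j$ there are at most $M_{i-1}^j$ words $u'$. Since $\sum_{j\ge1}(M_{i-1}/M_i)^j\le2/\Lambda$, we obtain (7.4). This is the reason for letting the alphabets grow with $i$.

*Step 3: iteration.* The matrix $E_i$ does not depend on $\omega$. By (7.3) and (7.4),
$$\mathbb E\|X_{i-1}\|_{HS}^2\le e^{O(Y)}Q_0,\qquad\mathbb E\|X_{i-1}E_i\|_{HS}^2\le e^{O(Y)}Q_0/\Lambda.$$
By Cauchy–Schwarz, the positive matrix $P_i:=|X_{i-1}E_iX_{i-1}^*|$ has expected trace at most $e^{O(Y)}Q_0\Lambda^{-1/2}$. Now
$$X_iX_i^*\ge e^{-Cq}X_{i-1}X_{i-1}^*-P_i,$$
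and so
$$X_AX_A^*\ge e^{-C'Y}\operatorname{Id}-\sum_iP_i.$$
By Markov's inequality, with high probability $\sum_iP_i$ has at most $Q_0/4$ eigenvalues above $\frac12e^{-C'Y}$. Then $X_A$ has at least $3Q_0/4$ singular values above $\frac12e^{-C'Y/2}$. By (7.2), with high probability $X'$ has at most $Q_0/4$ singular values above half of this threshold. The proposition follows. ∎

## 8 From singular values to resonances

We work on $H^2(I_1)$. We first bound $\mathcal T$. By Lemma 4.1, replacing each $\mathcal M_y^\circ$ by $\mathcal M_y^{\circ(2)}$ costs at most
$$C\nu^2\sum_ye^{G_y-3J_y/2}=O(\nu^{-\infty})\max_ye^{G_y}.$$
Here we used that $\sum_ye^{-J_y}\le C$ and $J_y\asymp\ell^{1.2}$. By (6.4), the mean square Hilbert–Schmidt norm of the new sum is at most $C\nu\sum_ye^{2G_y}$. Hence, with high probability,
$$\|\mathcal T\|\le\nu\,\Xi\,e^{-32q\mathsf G}.\tag{8.1}$$

We now fix $\tau^\circ$ and $\omega$ such that (8.1) and the conclusion of Proposition 7.1 hold. Only the $\xi_e$ remain random. Note that $k\le Q_0/2$ for large $\nu$.

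**Lemma 8.1.** *$T$ has a square submatrix $T_0$, of some size $k'\ge k$, with $\|T_0^{-1}\|\le\nu^3/\Xi$.*

*Proof.* We use the maximal volume argument of [GT]. Let $m_j$ be the largest modulus of a $j\times j$ minor of $T$, with $m_0=1$. Put $\alpha=\Xi\nu^{-2}$, and let $k'$ be the largest index that maximizes $m_j\alpha^{-j}$. Let $T_0$ be a submatrix realizing $m_{k'}$.

Since $m_{k'+1}<\alpha m_{k'}$, the entries of the Schur complement of $T_0$ are smaller than $\alpha$. So $T$ lies within $\alpha\sqrt{Q_0Q_A}\le\Xi/\nu$ of a matrix of rank $k'$. Proposition 7.1 then forces $k'\ge k$. By Cramer's rule, the entries of $T_0^{-1}$ are at most $m_{k'-1}/m_{k'}\le1/\alpha$. Finally $k'\le\nu$. ∎

Match the rows $u_0$ of $T_0$ with its columns $u_A$ by any bijection. Let $\mathcal E$ be the set of the $k'$ corresponding words $e=u_A\mathsf tu_0$.

**Lemma 8.2. "Closing the cycle".** *For any numbers $c_e$ of modulus one, the operator $\mathcal R_1=\sum_{e\in\mathcal E}c_e\mathcal M_e^\circ\mathcal T$ has $k'$ resonances of modulus greater than $\rho:=\Xi/(2\nu^3)$.*

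*Proof.* In $\mathcal M^\circ_e=\mathcal M^\circ_{u_A}\mathcal M^\circ_{\mathsf t}\mathcal M^\circ_{u_0}$, replace the middle factor by the rank one operator $\mathcal M^{\circ(1)}_{\mathsf t}$. This gives
$$f\longmapsto e^{F_{u_A\mathsf t}}\cdot(\mathcal M^\circ_{u_0}f)(x_{\mathsf t}).$$
Accordingly $\mathcal R_1=\mathsf A\mathsf B+\mathcal D$, where:

- $\mathsf A:\mathbb C^{\mathcal E}\to H^2$ has columns $c_ee^{F_{u_A\mathsf t}}$;
- $\mathsf B:H^2\to\mathbb C^{\mathcal E}$ has rows $f\mapsto(\mathcal M^\circ_{u_0}\mathcal Tf)(x_{\mathsf t})$;
- $\mathcal D$ is the error made in the replacement.

By the definition of $T$, we have $\mathsf B\mathsf A=T_0\operatorname{diag}(c_e)$. So $\|(\mathsf B\mathsf A)^{-1}\|\le1/(2\rho)$, and $\mathsf A\mathsf B$ has $k'$ eigenvalues of modulus at least $2\rho$.

We have $k'\le\nu$ and $e^{-J_{\mathsf t}}=\nu^{-30+o(1)}$. Lemma 4.1 and (8.1) therefore give
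$$\|\mathsf A\|\,\|\mathsf B\|\le\nu^3\Xi,\qquad\|\mathcal D\|\le\nu\cdot\nu^{3/2}\cdot\nu^{-29/2+o(1)}\cdot\nu\,\Xi=\nu^{-11+o(1)}\Xi.$$
On the circle $|z|=\rho$,
$$\|(z-\mathsf A\mathsf B)^{-1}\|=\rho^{-1}\big\|\operatorname{Id}+\mathsf A(z-\mathsf B\mathsf A)^{-1}\mathsf B\big\|\le6\nu^9/\Xi<\|\mathcal D\|^{-1}.$$
Thus the spectrum of $\mathsf A\mathsf B+t\mathcal D$ avoids this circle for $0\le t\le1$. The spectral projector for its exterior keeps the rank $k'$. At $t=1$, the corresponding eigenvalues lie outside the essential spectral radius, so they are resonances. ∎

*Proof of Proposition 6.1.* Let $\zeta=k'^{-1/2}\sum_{e\in\mathcal E}\xi_e$. This is a standard Gaussian variable. It is independent of the variables $\xi_e-k'^{-1/2}\zeta$ for $e\in\mathcal E$, and of the $\xi_e$ for $e\notin\mathcal E$. Conditioning on all of these, we have
$$\mathcal R=\mathcal R_0+e^{i\varepsilon\zeta}\mathcal R_1,\qquad\varepsilon=\nu\sigma_{|e|}/\sqrt{k'},$$
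with $\mathcal R_1$ as in Lemma 8.2.

Since $|e|\asymp\ell$, (2.3) gives $\varepsilon\le1$ and $|\log\varepsilon|=O(\ell^{1.1})=o(n)$. By Lemma B.2, Lemma 8.2 and (6.2),
$$\mathbb E_\zeta\,v_k(\mathcal R)\ge\log\rho+\log\varepsilon-C=n(\gamma_\mu+o(1)).$$
This holds on an event of probability $1-o(1)$. On its complement we use $v_{k,r}\ge\log r$. Now (6.5) and (6.3) complete the proof. ∎

## 9 Proof of the main Theorems

### 9.1 Proof of Theorems 3.1 and 3.2

We first show that, for $0<d<\delta$,
$$\log|\lambda_{[\nu^d]}|\longrightarrow\Gamma(d)\qquad\text{in probability}.\tag{9.1}$$
The upper bound follows from Proposition 5.1 and the continuity of $\Gamma$ (Lemma A.1).

Fix $r>0$ with $\log r<\gamma_{\rm Weyl}$. The quantity $v_{k,r}(\mathcal M)$ lies between $\log r$ and $\Pr(G)$. If $k=o(k')$, then
$$v_{k',r}\le\log\max(|\lambda_k|,r)+o(1).\tag{9.2}$$
Apply (9.2) with $k'=[\nu^d]$ and $k=[\nu^{d_1}]$, where $d_1<d$ is close to $d$. For every $\epsilon>0$, we get $v_{[\nu^d],r}\le\Gamma(d)+\epsilon$ with high probability.

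On the other hand, Proposition 6.1 and Lemma A.1(2) give $\liminf\mathbb Ev_{[\nu^d],r}\ge\Gamma(d)$. Since these random variables are uniformly bounded, the two facts imply that $v_{[\nu^d],r}\to\Gamma(d)$ in probability.

Now apply (9.2) with $k=[\nu^d]$ and $k'=[\nu^{d_2}]$, where $d_2>d$ is close to $d$. As $\Gamma(d_2)\ge\gamma_{\rm Weyl}>\log r$, this gives the lower bound in (9.1).

Let $\gamma<\frac12\Pr(2G)$. If $0<d<D(\gamma)$, then $\Gamma(d)>\gamma$ by Lemma A.1(4). By (9.1), $\mathcal N(\nu,\gamma)\ge[\nu^d]$ with high probability. If $d'>d>D(\gamma)$, then $\Gamma(d)<\gamma$. By Proposition 5.1, $\mathcal N(\nu,\gamma)\le\nu^{d'}$ with high probability. This proves Theorem 3.2, and hence Theorem 3.1. ∎

### 9.2 Proof of Corollary 3.3

For an integer $j>1/\delta$, call $\nu$ *$j$-good* if $\log|\lambda_{[\nu^{\delta-1/j}]}|>\gamma_{\rm Weyl}-1/j$. Let $\mathcal U_j$ be the set of $\tau$ for which there is an integer $T_j\ge j$ such that more than $(1-1/j)T_j$ integers $\nu\le T_j$ are $j$-good.

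Resonances depend continuously on $\tau$, so $\mathcal U_j$ is open. By (9.1) and Markov's inequality, the probability that a given $T_j$ works tends to $1$ as $T_j\to\infty$. So (2.4) lies in $\mathcal U_j$ almost surely. Taking $\sigma_k=\epsilon/k!$ and letting $\epsilon\to0$ shows that $\mathcal U_j$ is dense.

Let $\tau\in\bigcap_j\mathcal U_j$. The union over $j$ of the sets of $j$-good integers $\nu\le T_j$ has upper density one. Along it, $\mathcal N(\nu,\gamma)\ge\nu^{\delta-o(1)}$ for every $\gamma<\gamma_{\rm Weyl}$. The reverse inequality is the deterministic part of Proposition 5.1. ∎

## Appendix A. Topological pressure

We use standard facts about mixing subshifts of finite type [Wa, EKW]. Entropy is affine and upper semicontinuous. Every invariant measure is a weak limit of ergodic measures whose entropies converge to its own.

**Lemma A.1.**

1. *$\Gamma$ is nonincreasing and continuous on $[0,\delta]$, with $\Gamma(0)=\frac12\Pr(2G)$ and $\Gamma(\delta)=\gamma_{\rm Weyl}$.*
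2. *For $d<\delta$, $\Gamma(d)=\sup\{\gamma_\mu:\mu\text{ ergodic},\ \dim\mu>d\}$.*
3. *If $\gamma>\Gamma(d)$, there is $\beta\in[0,1]$ with $\Pr\big(2\beta(G-\gamma)-(1-\beta)dJ\big)<0$. If $d>\delta$ one can take $\beta=0$.*
4. *If $\gamma<\Gamma(0)$, then $\Gamma(d)>\gamma$ for $d<D(\gamma)$, and $\Gamma(d)<\gamma$ for $d>D(\gamma)$.*

*Proof.* Left continuity follows from compactness and upper semicontinuity. For $d<\delta$, mixing a maximizer with a small multiple of $\mu_\delta$ makes its dimension strictly larger than $d$, and changes $\gamma_\mu$ only slightly. This gives right continuity and, after ergodic approximation, (2).

For (3), the upper semicontinuous function $\mu\mapsto\min\big(h(\mu)-d\mu(J),\,2(\gamma_\mu-\gamma)\big)$ is negative, so its maximum is negative. By the minimax theorem there is $\beta\in[0,1]$ with
$$\max_\mu\big[(1-\beta)(h(\mu)-d\mu(J))+2\beta(\gamma_\mu-\gamma)\big]<0.$$
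The left side is the stated pressure.

For the first part of (4), mix a maximizer for $D(\gamma)$ with a small multiple of a maximizer for $\Gamma(0)$. The second part follows from the definitions. ∎

**Lemma A.2.** *Let $\mu$ be ergodic with positive entropy. For large $p$ there is a set $\mathcal B$ of blocks with the properties stated in Section 6.1.*

*Proof.* Let $p'=[\sqrt p]$. The Shannon–McMillan–Breiman theorem, Birkhoff's theorem and primitivity give a set $\mathcal C$ of $e^{ph(\mu)+o(p)}$ loops $c$ at vertex $1$, of length $p-p'$, with
$$J_c=p\mu(J)+o(p),\qquad G_c=p\mu(G)+o(p).$$
There are also at least $2p$ loops $\mathsf m$ of length $p'$ at vertex $1$.

Fix $c\in\mathcal C$ and $0<j<p$. At most one $\mathsf m$ can occur in the word $\mathsf mc\mathsf m$ after exactly $j$ edges. Indeed, such an occurrence meets $c$ and at most one of the two copies of $\mathsf m$. It is therefore determined by the edges it shares with $c$, together with the periodicity forced by the overlap.

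By averaging, some $\mathsf m$ occurs in $\mathsf mc\mathsf m$ only at the two ends, for at least half of the $c\in\mathcal C$. The corresponding words $\mathsf mc$ occur in their own concatenations only at multiples of $p$. Finally, keep the largest class of these words on which $J_b$ and $G_b$ vary by at most $1$. This loses a factor $O(p^2)$. ∎

## Appendix B. Subharmonicity

Let $\mathcal K_0,\mathcal K_1$ be operators as in Theorem 2.2.

**Lemma B.1.** *The function $t\mapsto v_{k,r}(\mathcal K_1+t\mathcal K_0)$ is subharmonic on $\mathbb C$ for $r>0$. For $r=0$ it is subharmonic or identically $-\infty$.*

*Proof.* Let $r>0$. Near a given $t$, Theorem 2.2 and a Riesz projection give a holomorphic matrix $H(t)$. Its eigenvalues are resonances, and they include all those of modulus at least $r$. Then
$$k\,v_{k,r}=\max_{0\le j\le k}\big[\log\operatorname{spr}(\wedge^jH(t))+(k-j)\log r\big],$$
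where $\operatorname{spr}$ is the spectral radius. The logarithm of the spectral radius of a holomorphic family is subharmonic [Ve]. The case $r=0$ is a decreasing limit. ∎

**Lemma B.2.** *Let $\zeta$ be a standard Gaussian variable and $0<\varepsilon\le1$. With an absolute constant $C$,*
$$\mathbb E\,v_k(\mathcal K_0+e^{i\varepsilon\zeta}\mathcal K_1)\ge v_k(\mathcal K_1)+\log\varepsilon-C.$$

*Proof.* We may assume that $v_k(\mathcal K_1)$ is finite. The subharmonic function $u(t)=v_k(\mathcal K_1+t\mathcal K_0)$ satisfies $u(t)\le\log^+|t|+O(1)$. The representation theorem for subharmonic functions of order zero [HK, Ch. 4] gives
$$u(t)=u(0)+\int\log|1-t/a|\,dm(a),$$
where $m$ is a positive measure of mass at most one.

The left side of the lemma equals $\mathbb E\,u(t)$ with $t=e^{-i\varepsilon\zeta}$. The law of $t$ has density at most $C/\varepsilon$ on the unit circle. So for $|a|\le2$ we have $\mathbb E\log|1-t/a|\ge\log\varepsilon-C$. For $|a|\ge2$ the integrand is at least $-\log2$. ∎
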